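# The longest increasing subsequence of a Mallows permutation: from Tracy–Widom to Gaussian fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the length $L_n$ of the longest increasing subsequence of a Mallows permutation, for every regime of the parameter $q=q_n\in(0,1]$. The limit law is Tracy–Widom if and only if $n(1-q)\to0$, and Gaussian if and only if $nq(1-q)\to\infty$. When $n(1-q)$ has a positive finite limit, we obtain a family of crossover laws, given by the directed landscape in a quadratic potential. When $q\to1$ and $n(1-q)\to\infty$, the variance is asymptotic to a constant times $n(1-q)^{2/3}$. This answers questions of Bhatnagar–Peled and Basu–Bhatnagar.

## 1. Introduction

A Mallows permutation $w\in S_n$ has probability proportional to $q^{\operatorname{inv}(w)}$, where $\operatorname{inv}$ counts inversions. Throughout, $0<q\le1$, and $q$ may depend on $n$.

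He [He] found the limit laws of the number of descents of $w$ and $w^{-1}$ with $q$ varying with $n$. We solve the corresponding problem for the length $L_n$ of the longest increasing subsequence, whose distribution was asked for by Borodin, Diaconis and Fulman [BDF].

### Previous results

- For $q=1$, Baik, Deift and Johansson [BDJ] proved that $(L_n-2\sqrt n)/n^{1/6}$ converges, with all moments, to the GUE Tracy–Widom law.
- Mueller and Starr [MS] proved a law of large numbers when $n(1-q)$ converges.
- Bhatnagar and Peled [BP] proved that $L_n/(n\sqrt{1-q})\to1$ when $q\to1$ and $n(1-q)\to\infty$, and that $\operatorname{Var}L_n\le n-1$ always. They asked for the variance and the limit law as $q\to1$.
- Basu and Bhatnagar [BB] proved a central limit theorem for fixed $q<1$. They observed that the Tracy–Widom limit persists for $1-q=o(n^{-4/3})$. They asked exactly when the limit is Tracy–Widom, and whether it is ever neither Tracy–Widom nor Gaussian.

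To my knowledge, neither the limit law nor the order of the variance was known between these two extremes. Such fluctuations are known for very few non-uniform permutations; see the recent discussion in [BD].

### New results

Write
$$q=e^{-\theta},\qquad \beta=n\theta,\qquad N=\theta^{-1/2},\qquad T_n=\operatorname{arcosh}(e^{\beta/2}),\qquad M_n=NT_n,$$
with $M_n=\sqrt n$ if $q=1$. Let $\mathcal L$ be the directed landscape, and let $\|\pi\|_{\mathcal L}$ be the length of a path in it (see Section 2). For $T\ge0$ define
$$\chi_T=\sup\Big\{\|\pi\|_{\mathcal L}-4T^2\int_0^1\pi(t)^2\,dt\ :\ \pi\in C[0,1],\ \pi(0)=\pi(1)=0\Big\}.$$
Then $\chi_0$ has the GUE Tracy–Widom law.

**Theorem 1.** Suppose $n(1-q)\to\beta_0\in[0,\infty)$, and let $T=\operatorname{arcosh}(e^{\beta_0/2})$. Then
$$\frac{L_n-2M_n}{M_n^{1/3}}\longrightarrow\chi_T$$
in law, with convergence of all moments.

**Theorem 2.** There are absolute constants $\sigma,\gamma>0$ such that, if $q\to1$ and $n(1-q)\to\infty$, then
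$$\mathbb EL_n=2M_n-(\gamma+o(1))\,n(1-q)^{5/6},\qquad \operatorname{Var}L_n=(\sigma^2+o(1))\,n(1-q)^{2/3},$$
and $(L_n-\mathbb EL_n)/\sqrt{\operatorname{Var}L_n}\to\mathcal N(0,1)$ in law.

**Theorem 3.**

(a) No $\chi_T$ is Gaussian. If $T\ne T'$, then $\chi_T$ does not have the law of $a\chi_{T'}+b$ for any $a>0$ and $b\in\mathbb R$.

(b) As $T\to0$, $\chi_T\to\chi_0$. As $T\to\infty$, the standardization of $\chi_T$ converges in law to $\mathcal N(0,1)$.

**Corollary 4.** Let $q_n\in(0,1]$ be any sequence.

(a) Some normalization $(L_n-a_n)/b_n$, with $b_n>0$, converges to the Tracy–Widom law if and only if $n(1-q_n)\to0$.

(b) Some such normalization converges to $\mathcal N(0,1)$ if and only if $nq_n(1-q_n)\to\infty$.

(c) Uniformly in $n\ge2$ and $1/n\le q\le1$,
$$\operatorname{Var}L_n\asymp q\big(n^{1/3}+n(1-q)^{2/3}\big).$$

As $\beta\to0$, we have $2M_n=2\sqrt n+(\frac16+o(1))n^{3/2}\theta$. So the earlier threshold $n^{-4/3}$ is where the centering changes. The limit law changes only at $1/n$.

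The constants $\sigma$ and $\gamma$ are identified as limits in Section 5, but not in closed form. We do not treat $q>1$.

### Method

Section 3 couples $L_n$ with last passage percolation in a Poisson process of intensity $\operatorname{sech}^2((a-b)/N)$. This process is a slight thinning of a homogeneous one. Section 4 shows that such a thinning acts on the directed landscape as a deterministic potential. The key step is a rigidity property of the landscape, Lemma 4.2. Sections 5 and 6 prove approximate additivity, first for the Poisson model and then for the permutation, and deduce the Gaussian limit.

## 2. Tools and notation

We write $\|\cdot\|_p$ for the $L^p$ norm. Constants $c,C,C_p$ are positive and may change from line to line.

### 2.1 Mallows permutations

We use two standard facts [BP, Theorem 1.1 and Section 2].

**(M1)** The patterns (relative orders) of $w$ on disjoint intervals of positions are independent Mallows permutations with parameter $q$. Also $w^{-1}$ has the law of $w$, so the pattern formed by an interval of values is Mallows as well.

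**(M2)** $\mathbb P(|w(i)-i|\ge t)\le2q^t$ for integers $t\ge1$.

### 2.2 The directed landscape

Write $u=(x,t)$ and $u'=(x',t')$, and let $\mathbb R^4_\uparrow=\{(u;u'):t<t'\}$. The directed landscape [DOV] is a random continuous function $\mathcal L$ on $\mathbb R^4_\uparrow$ satisfying
$$\mathcal L(u;u')=\max_y\{\mathcal L(u;y,r)+\mathcal L(y,r;u')\},\qquad t<r<t'.$$
Its restrictions to time intervals with disjoint interiors are independent. Its law is invariant under translations and under the scaling $\mathcal L\mapsto a^{-1}\mathcal L(a^2x,a^3t;a^2x',a^3t')$.

The length of a continuous path is
$$\|\pi\|_{\mathcal L}=\inf\sum_i\mathcal L(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i),$$
where the infimum is over partitions of its time interval. Geodesics, meaning paths from $u$ to $u'$ of length $\mathcal L(u;u')$, exist. Thus $\chi_0=\mathcal L(0,0;0,1)$. This Tracy–Widom variable satisfies $\mathbb E\chi_0<0$ and $\log\mathbb P(\chi_0>y)\sim-\frac43y^{3/2}$.

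**(D1)** [DOV, Corollary 10.7] For each bounded time interval there is a random $\Xi<\infty$ such that, for all $t<t'$ in that interval, all $R>0$ and all $|x|,|x'|\le R$,
$$\Big|\mathcal L(u;u')+\frac{(x'-x)^2}{t'-t}\Big|\le e(R):=\Xi\log^2(2+R).$$

**(D2)** [GHZ, Theorem 1.1] Let $\pi_0$ be the geodesic from $(0,0)$ to $(0,1)$. Conditionally on $\chi_0>y$, the path $2y^{1/4}\pi_0$ converges in law in $C[0,1]$ to a Brownian bridge as $y\to\infty$.

### 2.3 Poisson last passage with a potential

Fix $s\ge1$. Take a Poisson process of intensity $2s^5$ in the $(x,t)$-plane, and give its points independent uniform marks in $[0,s^2]$. For a function $V:\mathbb R\to[0,s^2]$, keep the points whose mark is at least $V(x)$.

Let $d_s^V(u;u')$ be the largest number of kept points, other than $u$, on an $s$-Lipschitz path $t\mapsto\pi(t)$ from $u$ to $u'$. It is $-\infty$ if there is no such path. We call a maximizing path a *$V$-geodesic*. Set
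$$W_s^V(u;u')=\frac{d_s^V(u;u')-2s^3(t'-t)}s .$$
This weight is nonincreasing in $V$. It is superadditive:
$$W_s^V(u;u')\ge W_s^V(u;z)+W_s^V(z;u'),$$
with equality when $z$ lies on a $V$-geodesic from $u$ to $u'$.

The change of variables
$$(a,b)=(s^3t+s^2x,\ s^3t-s^2x)\tag{2.1}$$
turns $d_s^V$ into the size of the longest increasing chain, in a rectangle, of a Poisson process of intensity $1-V(x)/s^2$.

Our main external input is the following theorem of Dauvergne and Virág.

**(P)** [DV, Theorem 1.7 and the subsequent remark on the choice of direction] Along any sequence $s\to\infty$ there is a coupling in which $W_s^0\to\mathcal L$ almost surely, uniformly on compact subsets of $\mathbb R^4_\uparrow$. For each such compact set $Q$ there is $c>0$ with
$$\limsup_{s\to\infty}\mathbb E\exp\big(c\sup_Q|W_s^0|\big)<\infty.$$

We record three consequences of scaling. For a constant $v\in[0,s^2/2]$, put $\lambda=\sqrt{1-v/s^2}$. Dilation gives, jointly in $u,u'$,
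$$W_s^v(u;u')\overset d=W_s^0(\lambda u;\lambda u')-\hat v\,(t'-t),\qquad \hat v=\frac{2v}{1+\lambda}\in[v,2v].\tag{2.2}$$
In a homogeneous process, the law of the longest chain in a rectangle depends only on the area. Together with (P), this gives, for large $s$ and all $\ell\ge1$,
$$\big\|(W_s^v(0,0;0,\ell)+v\ell)_+\big\|_p\le C_p\ell^{1/3}.\tag{2.3}$$
For the same reason, if $|x|\le\frac34s\ell$ and $\ell'=\sqrt{\ell^2-x^2/s^2}\in[\ell/2,\ell]$, then
$$W_s^0(0,0;x,\ell)\ \text{ is stochastically dominated by }\ W_s^0(0,0;0,\ell')-x^2/\ell.\tag{2.4}$$

## 3. From the permutation to a Poisson process

Let $\Lambda_n$ be the size of the longest increasing chain in a Poisson process on $[0,M_n]^2$ of intensity $\operatorname{sech}^2((a-b)/N)$.

**Proposition 3.1.** If $n$ is large and $0<\beta\le n^{0.02}$, there is a coupling such that $\|L_n-\Lambda_n\|_p\le C_pn^{0.06}$ for all $p\ge1$.

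The Gibbs representation and the density $\rho$ used below are due to Starr [S]. Mueller and Starr [MS] used them for the law of large numbers. Exact formulas for rectangle counts, as in Step 1, were used in [SW].

*Proof.* On $[0,1]^2$ define
$$\Phi(x,y)=-\frac1\beta\log\Big(1-\frac{(1-e^{-\beta x})(1-e^{-\beta y})}{1-e^{-\beta}}\Big),\qquad J=x+y-2\Phi .$$
Then $\Phi$ is a distribution function with uniform marginals. In particular it is $1$-Lipschitz in each variable, and $0\le J\le1$. Differentiation shows that its density is
$$\rho=\frac{\beta}{1-e^{-\beta}}\,e^{-\beta J}.\tag{3.1}$$

*Step 1: rectangle counts.* Let $H(i,j)=\#\{k\le i:w(k)\le j\}$. We claim that, for $t\ge2$,
$$\mathbb P\big(|H(i,j)-n\Phi(i/n,j/n)|\ge t\big)\le(n+1)e^{-(t-2)^2/(2n)}.\tag{3.2}$$
We may assume $0<i,j<n$. Record for each position whether its value is small ($\le j$) or large. The resulting word has probability proportional to $q$ raised to the number of pairs in which a large letter precedes a small one. Hence
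$$\mathbb P(H=h)\ \propto\ q^{(i-h)(j-h)}\binom ih_q\binom{n-i}{j-h}_q .$$
For real $h$ between $\max(0,i+j-n)$ and $\min(i,j)$, put
$$r(h)=\frac{(q^{h-i}-1)(q^{h-j}-1)}{(1-q^h)(1-q^{n-i-j+h})}.$$
Then
$$r(h+1)\le\frac{\mathbb P(H=h+1)}{\mathbb P(H=h)}=\frac{q\,(q^{h-i}-1)(q^{h-j}-1)}{(1-q^{h+1})(1-q^{n-i-j+h+1})}\le r(h).$$
Solving $r(h_*)=1$ gives $q^{h_*}=1-(1-q^i)(1-q^j)/(1-q^n)$, that is, $h_*=n\Phi(i/n,j/n)$.

Each of the four factors makes $\log r$ decrease, and the first alone gives $(\log r)'\le-1/(i-h)\le-1/n$. Multiplying the ratios outwards from $h_*$ proves (3.2).

*Step 2: conditional densities.* Let $Z_1,\dots,Z_n\in[0,1]^2$ have joint density proportional to $q$ raised to the number of pairs that are incomparable in the coordinatewise order. This weight depends only on the permutation induced by the points. So that permutation is Mallows, and the ordered $x$-coordinates and ordered $y$-coordinates are uniform order statistics.

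Let $I_k(z)$ count the points $Z_l$, $l\ne k$, that are incomparable with $z$. If $i$ of the $n$ points lie to the left of $z$ and $j$ lie below it, then $I_k(z)$ is within $1$ of $i+j-2H(i,j)$. By (3.2), a union bound and the Dvoretzky–Kiefer–Wolfowitz inequality, the event
$$G_k=\Big\{\sup_z|I_k(z)-nJ(z)|\le n^{0.52}\Big\}$$
has probability at least $1-e^{-cn^{0.04}}$.

The conditional density $g_k$ of $Z_k$ given all the other points is proportional to $e^{-\theta I_k}$. We have $\theta n^{0.52}\le n^{-0.46}$. So (3.1) gives $|g_k/\rho-1|\le3n^{-0.46}$ on $G_k$. It also gives $g_k/\rho\le e^{2\beta}$ always.

The density of $Z_k$ given $Z_1,\dots,Z_{k-1}$ is $f_k=\mathbb E[g_k\mid Z_1,\dots,Z_{k-1}]$. Therefore
$$\sup|f_k/\rho-1|\le3n^{-0.46}+e^{2\beta}\,\mathbb P(G_k^c\mid Z_1,\dots,Z_{k-1}).$$
Put $\delta=n^{-0.45}$. By Markov's inequality, outside an event of probability $e^{-cn^{0.04}}$,
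$$(1-\delta)\rho\le f_k\le(1+\delta)\rho\qquad\text{for all }k.\tag{3.3}$$
On histories where this bound on $f_k$ fails, replace $f_k$ by $\rho$. This defines a sequence $\tilde Z$ whose conditional densities always satisfy (3.3). It can be coupled to equal $Z$ outside the exceptional event.

*Step 3: the coupling.* Let independent proposals with density $\rho$ arrive at the times of a rate-one Poisson process. Give each a uniform label in $[0,1]$. Generate $\tilde Z$ by rejection sampling: while looking for $\tilde Z_k$, accept a proposal $z$ if its label is at most $f_k(z)/((1+\delta)\rho(z))$. Labels at most $1-2\delta$ always pass this test.

Define three Poisson processes:

- $\omega$ consists of the proposals arriving by time $n$;
- $\omega_+$ consists of those arriving by time $n(1+4\delta)$;
- $\omega_-$ consists of those arriving by time $n(1-\delta)$ with label at most $1-2\delta$.

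With probability at least $1-e^{-c\delta^2n}$, at most $n$ proposals arrive by time $n(1-\delta)$, and at least $n$ proposals with label at most $1-2\delta$ arrive by time $n(1+4\delta)$. On this event, both $\omega$ and $\{\tilde Z_1,\dots,\tilde Z_n\}$ contain $\omega_-$ and are contained in $\omega_+$.

Apply to both coordinates the increasing map $x\mapsto a$ given by
$$\tanh(a/N)=\frac{1-e^{-\beta x}}{\sqrt{1-e^{-\beta}}}.$$
It maps $[0,1]$ onto $[0,M_n]$. It turns $n\Phi$ into $-N^2\log(1-\tanh\frac aN\tanh\frac bN)$, whose mixed derivative is $\operatorname{sech}^2((a-b)/N)$. So the longest chain of $\omega$ has the law of $\Lambda_n$.

Let $d_\pm$ be the sizes of the longest chains of $\omega_\pm$. In the new coordinates $\omega_+$ has intensity at most $2$. Since $\sqrt n\le M_n\le\sqrt n(1+\sqrt\beta/2)$, (P) gives $\|d_+\|_p\le C_pn^{0.51}$.

The process $\omega_-$ is obtained from $\omega_+$ by deleting points independently, each with probability at most $7\delta$. Applying this to a longest chain of $\omega_+$ gives
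$$\|d_+-d_-\|_p\le C_p(1+\delta\|d_+\|_p)\le C_pn^{0.06}.$$
On the exceptional events, use $|L_n-\Lambda_n|\le n+|\omega|$ and Cauchy–Schwarz. ∎

## 4. Thinning acts as a potential

### 4.1 Moment bounds

**Lemma 4.1.** Fix $A>0$ and a compact set $Q\subset\mathbb R^4_\uparrow$. For all large $s$ and all $V$ with $0\le V(x)\le\min(Ax^2,s^2)$, we have $\|\sup_Q|W_s^V|\,\|_p\le C_p$ for every $p$.

*Proof.* The upper tail follows from $W_s^V\le W_s^0$ and (P).

For the lower tail, choose $b\ge1$ so that all endpoints from $Q$ lie in $[-b,b]^2$. We first show that
$$\mathbb P(\text{some $0$-geodesic with endpoints in $Q$ reaches }|x|=R)\le Ce^{-cR^2}.\tag{4.1}$$
Paths are $s$-Lipschitz, so we may assume $R\le3bs$. Suppose a geodesic from $u$ to $u'$ contains $z=(R,r)$. Superadditivity gives
$$W_s^0(u;z)\le W_s^0(0,-2b;R,2b)-W_s^0(0,-2b;u)-W_s^0(z;R,2b).$$
By (2.4), (P) and translation invariance, the right side is at most $-R^2/(4b)+\xi$. Here $\xi$ does not depend on $u$ or $r$, and has an exponential tail uniformly in $R$ and $s$. Time reversal gives the same kind of bound for $W_s^0(z;u')$. The two weights add up to $W_s^0(u;u')\ge-\sup_Q|W_s^0|$. This and reflection symmetry prove (4.1).

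By dilation, applied to the compact set $\bigcup_{1/2\le\lambda\le1}\lambda Q$, the bound (4.1) also holds for $v$-geodesics, uniformly in constants $v\le s^2/2$.

For $2b\le R\le s/\sqrt{2A}$, take $v=AR^2$. If all $v$-geodesics with endpoints in $Q$ stay in $|x|<R$, then $W_s^V\ge W_s^v$ on $Q$. By (2.2),
$$\mathbb P\big(\inf_QW_s^V<-(4bA+1)R^2\big)\le Ce^{-cR^2}.$$
Also $W_s^V\ge-4bs^2$ on $Q$ deterministically. Together these give a uniform exponential lower tail. ∎

### 4.2 Rigidity

The next proof replaces one time slab at a time, in the spirit of the Lindeberg and Efron–Stein arguments.

**Lemma 4.2.** Let $\mathcal L,\mathcal L'$ be directed landscapes on one probability space. Suppose that the restrictions of the pair $(\mathcal L,\mathcal L')$ to time intervals with disjoint interiors are independent. Suppose also that, for a constant $v$,
$$|\mathcal L(u;u')-\mathcal L'(u;u')|\le v(t'-t)\qquad\text{on }\mathbb R^4_\uparrow .$$
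Then $\mathcal L=\mathcal L'$ almost surely.

*Proof.* Fix $(u;u')$. Put $\tau=t'-t$ and $D=\mathcal L(u;u')-\mathcal L'(u;u')$, so that $|D|\le v\tau$.

Divide $[t,t']$ into $k$ equal parts at times $t_0<\dots<t_k$. Let $A_i=\mathcal L(\cdot,t_{i-1};\cdot,t_i)$, and define $B_i$ likewise from $\mathcal L'$. Let
$$F(A_1,\dots,A_k)=\sup\Big\{\sum_iA_i(x_{i-1},x_i):x_0=x,\ x_k=x'\Big\}.$$
By the composition law, $D=\sum_i\Delta_i$, where
$$\Delta_i=F(A_1,\dots,A_i,B_{i+1},\dots,B_k)-F(A_1,\dots,A_{i-1},B_i,\dots,B_k).$$
We have $|\Delta_i|\le v\tau/k$. In particular, all these values of $F$ are integrable.

Let $\mathcal G_i$ be generated by the pairs $(A_j,B_j)$ with $j\ne i$. The pair $(A_i,B_i)$ is independent of $\mathcal G_i$, and $A_i$ has the same law as $B_i$. Hence $\mathbb E[\Delta_i\mid\mathcal G_i]=0$. For any bounded $\mathcal G_i$-measurable variables $D_i$, it follows that
$$\mathbb ED^2=\sum_i\mathbb E[\Delta_i(D-D_i)]\le v\tau\int_0^1\mathbb E|D-D_{\lceil kr\rceil}|\,dr.\tag{4.2}$$

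For $1<i<k$, omit slab $i$ and set
$$X_i=\sup_y\{\mathcal L(u;y,t_{i-1})+\mathcal L(y,t_i;u')\}.$$
Define $X_i'$ likewise from $\mathcal L'$. Both are $\mathcal G_i$-measurable. Let $D_i$ be $X_i-X_i'$ truncated to $[-v\tau,v\tau]$, and let $D_1=D_k=0$.

Fix $r\in(0,1)$ and let $k\to\infty$. By (D1), the supremum defining $X_{\lceil kr\rceil}$ can be restricted to a random compact set independent of $k$. Continuity and the composition law then give $X_{\lceil kr\rceil}\to\mathcal L(u;u')$. The same holds for $\mathcal L'$, so $D_{\lceil kr\rceil}\to D$ almost surely.

By bounded convergence, the right side of (4.2) tends to zero. Thus $D=0$ almost surely, and continuity completes the proof. ∎

**Lemma 4.3.** For each constant $v\ge0$ and compact set $Q\subset\mathbb R^4_\uparrow$, as $s\to\infty$,
$$\sup_Q\big|W_s^v+v(t'-t)-W_s^0\big|\to0\qquad\text{in probability}.$$

*Proof.* By (P) and (2.2), each of $W_s^0$ and $W_s^v+v(t'-t)$ converges in law to a directed landscape, locally uniformly. So every subsequence has a further subsequence along which the pair converges in law, say to $(\mathcal L,\mathcal L')$. The limiting pair inherits independence over time intervals from the marked Poisson process.

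Fix $(u;u')$, and choose a $0$-geodesic without looking at the marks. It contains $(2+o(1))s^3(t'-t)$ points, and each is deleted independently with probability $v/s^2$. Hence
$$0\le W_s^0(u;u')-W_s^v(u;u')\le2v(t'-t)+o(1),$$
where the $o(1)$ terms tend to zero in probability.

It follows that $|\mathcal L-\mathcal L'|\le v(t'-t)$ at rational arguments, and so everywhere. Lemma 4.2 gives $\mathcal L=\mathcal L'$. ∎

### 4.3 General potentials

**Proposition 4.4.** Let $s\to\infty$ along a sequence. Let $V_s:\mathbb R\to[0,s^2]$ converge locally uniformly to a continuous function $V$. For each $\tau>0$, the weight $W_s^{V_s}(0,0;0,\tau)$ converges in law to
$$S=\sup\Big\{\|\pi\|_{\mathcal L}-\int_0^\tau V(\pi(t))\,dt:\ \pi\in C[0,\tau],\ \pi(0)=\pi(\tau)=0\Big\}.$$
The supremum is almost surely attained.

*Proof.* Use the coupling in (P) and add independent marks. By Lemma 4.3, every subsequence has a further subsequence along which, almost surely,
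$$\widetilde W_s^v:=W_s^v+v(t'-t)\to\mathcal L\quad\text{locally uniformly, for every rational }v\ge0.$$
It suffices to prove almost sure convergence along such a subsequence. The rest of the argument is deterministic. Take $e(R)$ from (D1) for the time interval $[-1,\tau]$.

*A bound that allows short times.* Suppose $u_s\to u$ and $u_s'\to u'$, with $0\le t\le t'\le\tau$ and $|x|,|x'|\le R$. Then
$$\limsup_s\widetilde W_s^v(u_s;u_s')\le-\frac{(x'-x)^2}{t'-t}+2e(R).\tag{4.3}$$
When $t=t'$, the fraction means $0$ if $x=x'$ and $+\infty$ otherwise. To prove (4.3), use
$$\widetilde W_s^v(u_s;u_s')\le\widetilde W_s^v(x,t-h;u_s')-\widetilde W_s^v(x,t-h;u_s).$$
Let $s\to\infty$, apply (D1), and then let $h\downarrow0$.

*Lower bound.* Fix a path $\pi$ as in the definition of $S$, a number $\eta>0$, and $R>\max|\pi|+2\eta$. Choose a partition $(t_i)$ so fine that $\pi$ oscillates by at most $\eta$ on each part and
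$$4\eta^2/(t_i-t_{i-1})>5e(R)\qquad\text{for all }i.$$
Put $u_i=(\pi(t_i),t_i)$ and $E_i=[\pi(t_i)-2\eta,\pi(t_i)+2\eta]$. Choose rationals $v_i$ with $0<v_i-\max_{E_i}V<\eta$.

We claim that, for large $s$, every $v_i$-geodesic from $u_{i-1}$ to $u_i$ stays in $E_i$. Otherwise, along a subsequence, such geodesics contain points $z_s\to z$ whose spatial coordinate is an endpoint of $E_i$.

The point $z$ is at horizontal distance at least $\eta$ from the segment joining $u_{i-1}$ to $u_i$. Passing through $z$ therefore increases the cost $\sum(\Delta x)^2/\Delta t$ by at least $4\eta^2/(t_i-t_{i-1})$. Apply (4.3) to the two pieces and (D1) to $\mathcal L(u_{i-1};u_i)$. This gives $4\eta^2/(t_i-t_{i-1})\le5e(R)$, a contradiction.

For large $s$ we have $V_s\le v_i$ on $E_i$, so these geodesics lose no points under $V_s$. Concatenating them gives
$$\liminf_sW_s^{V_s}(0,0;0,\tau)\ge\sum_i\big(\mathcal L(u_{i-1};u_i)-v_i(t_i-t_{i-1})\big)\ge\|\pi\|_{\mathcal L}-\sum_iv_i(t_i-t_{i-1}).$$
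Let $\eta\to0$ and take the supremum over $\pi$. The lower limit is at least $S$. Testing with a geodesic of $\mathcal L$ shows that $S>-\infty$.

*Compactness.* Let $\pi_s$ be $V_s$-geodesics from $(0,0)$ to $(0,\tau)$. However we cut $\pi_s$ into pieces, the sum of the $W_s^0$-weights between the cut points is at least $W_s^{V_s}(0,0;0,\tau)\ge S-o(1)$.

If infinitely many $\pi_s$ reach $|x|=R$, cut there and apply (4.3) along a subsequence. This gives $S\le-R^2/\tau+4e(R)$, which fails for large $R$. So the paths are uniformly bounded.

If they were not equicontinuous, then along a subsequence two points of $\pi_s$ would converge to distinct points with the same time coordinate. Cutting at those points and applying (4.3) would give $S=-\infty$. So $(\pi_s)$ is precompact in $C[0,\tau]$.

*Upper bound.* Pass to a subsequence that realizes the upper limit of the weights and along which $\pi_s\to\pi$ uniformly. Fix a partition $(t_i)$, and put $u_i=(\pi(t_i),t_i)$. Let each $v_i\ge0$ be a rational that is either zero or strictly less than the minimum of $V\circ\pi$ on $[t_{i-1},t_i]$.

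For large $s$, we have $V_s\circ\pi_s\ge v_i$ on that interval. Hence
$$\limsup_sW_s^{V_s}(0,0;0,\tau)\le\sum_i\big(\mathcal L(u_{i-1};u_i)-v_i(t_i-t_{i-1})\big).$$
Refining a partition can only decrease $\sum_i\mathcal L(u_{i-1};u_i)$. So, taking the infimum over partitions and over the $v_i$, the upper limit is at most
$$\|\pi\|_{\mathcal L}-\int_0^\tau V(\pi(t))\,dt\le S.$$
This proves convergence and shows that $\pi$ attains the supremum. ∎

### 4.4 Proof of Theorem 1

Indices with $q=1$ are covered by [BDJ]. Otherwise take $s=M_n^{1/3}$ in (2.1). Then
$$\frac{\Lambda_n-2M_n}{M_n^{1/3}}\overset d=W_s^{V_s}(0,0;0,1),\qquad V_s(x)=s^2\tanh^2(2T_nx/s).$$
Here $V_s(x)\le4T_n^2x^2$, and $V_s(x)\to4T^2x^2$ locally uniformly. Proposition 4.4 and Lemma 4.1 give convergence to $\chi_T$ with all moments. Since $M_n^{1/3}\ge n^{1/6}$, Proposition 3.1 transfers this to $L_n$. ∎

### 4.5 Proof of Theorem 3(a)

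Testing with the geodesic $\pi_0$ gives
$$\chi_0-4T^2\max\pi_0^2\le\chi_T\le\chi_0.\tag{4.4}$$
Let $G(y)=\mathbb P(\chi_0>y)$. By (D2), for every $\varepsilon>0$,
$$(1-o(1))\,G(y+\varepsilon)\le\mathbb P(\chi_T>y)\le G(y)\qquad(y\to\infty).\tag{4.5}$$
Thus $\log\mathbb P(\chi_T>y)\sim-\frac43y^{3/2}$. In particular, $\chi_T$ is unbounded above and is not Gaussian.

Next, the zero path has length $-\infty$ almost surely. Indeed, for each $k$ its length is at most $k^{-1/3}$ times a sum of $k$ independent Tracy–Widom variables, and these have negative mean. So a maximizer for $\chi_T$ is not identically zero. Using it as a competitor for $\chi_{T'}$ shows that $\chi_T<\chi_{T'}$ almost surely whenever $T>T'$.

Suppose now that $\chi_T\overset d=a\chi_{T'}+b$ with $a>0$. We may assume $T>T'$. The tail asymptotics force $a=1$, and comparing means gives $b<0$. Then (4.5), with $\varepsilon=|b|/2$, gives
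$$(1-o(1))\,G(y+\varepsilon)\le G(y+2\varepsilon).$$
This implies $\log G(y)=o(y)$, a contradiction. ∎

## 5. The Poisson model over long times

### 5.1 Approximate additivity

Block decompositions were used to prove Gaussian limits in narrow strips by Chatterjee and Dey [CD] and by Dey, Joseph and Peled [DJP]. We use the following version.

Consider consecutive blocks $U_1,\dots,U_k$, and a random variable $X(U)$ for each union $U$ of consecutive blocks. Call this system *$(K,p)$-additive* if:

- the families $\{X(U'):U'\subset U\}$ attached to non-overlapping unions $U$ are mutually independent;
- $\|X(U\cup U')-X(U)-X(U')\|_p\le K$ whenever $U,U'$ are adjacent.

**Lemma 5.1.**

(a) In a $(K,p)$-additive system with $p\in\{2,4\}$, the remainder $\mathcal R=X(\bigcup_iU_i)-\sum_iX(U_i)$ satisfies
$$|\mathbb E\mathcal R|\le Kk,\qquad\|\mathcal R-\mathbb E\mathcal R\|_p\le10K\sqrt k .$$

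(b) Let $\tau_n\to\infty$ and let $K$ be fixed. Suppose that, for each integer $m\ge1$ and all large $n$, the variable $X_n$ is the total $X(\bigcup_i U_i)$ of a $(K,2)$-additive system with $(1+o(1))\tau_n/m$ blocks. Suppose that, for fixed $m$, the block variables have bounded fourth central moments. Suppose also that all but the last are identically distributed, with variance tending to $\sigma_m^2$.

Then $\sigma_*=\lim_m\sigma_m/\sqrt m$ exists, $\operatorname{Var}X_n/\tau_n\to\sigma_*^2$, and $(X_n-\mathbb EX_n)/\sqrt{\tau_n}\to\mathcal N(0,\sigma_*^2)$ in law.

*Proof.* (a) Split the list of blocks repeatedly into two nearly equal halves. This writes $\mathcal R$ as a sum of $k-1$ defects, each of norm at most $K$. At depth $j<\lceil\log_2k\rceil$ there are at most $2^j$ defects, and they are independent.

For independent centered variables and $p\in\{2,4\}$,
$$\Big\|\sum\xi_i\Big\|_p\le3^{1/4}\Big(\sum\|\xi_i\|_p^2\Big)^{1/2}.\tag{5.1}$$
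So the centered sum at depth $j$ has norm at most $2\cdot3^{1/4}K2^{j/2}$. Sum over $j$.

(b) Fix $m$. The centered sum of the block variables, divided by $\sqrt{\tau_n}$, has variance tending to $\sigma_m^2/m$. By Lyapunov's theorem it converges to $\mathcal N(0,\sigma_m^2/m)$.

By (a), its $L^2$ distance from $(X_n-\mathbb EX_n)/\sqrt{\tau_n}$ is at most $10K/\sqrt m+o(1)$. Comparing two values of $m$ shows that $\sigma_m/\sqrt m$ is Cauchy. Now let $m\to\infty$. ∎

### 5.2 The cost of pinning a path

For the rest of this section let $V(x)=s^2\tanh^2(2x/s)\le4x^2$, and set
$$Y_s(T)=W_s^V(0,0;0,T).$$
Taking $s=N^{1/3}$ in (2.1) gives
$$\Lambda_n\overset d=2M_n+N^{1/3}Y_s(T_n).\tag{5.2}$$
For fixed $T$, Proposition 4.4, Lemma 4.1 and scale invariance of $\mathcal L$ give
$$Y_s(T)\to Y(T):=T^{1/3}\chi_T\quad\text{in law, with all moments}.\tag{5.3}$$
For large $s$ and all $T\ge1$ we also have
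$$\|Y_s(T)\|_p\le C_pT.\tag{5.4}$$
The positive part is controlled by (2.3). For the negative part, use superadditivity over intervals with lengths in $[1,2]$, and Lemma 4.1.

**Proposition 5.2.** There is a constant $K$ such that, for all large $s$ and all $T',T''\ge1$, the nonnegative variable
$$D=W_s^V(0,-T';0,T'')-W_s^V(0,-T';0,0)-W_s^V(0,0;0,T'')$$
satisfies $\|D\|_4\le K$.

*Proof.* Choose $C_0$ with $|\mathbb EY_s(1)|\le C_0$ for large $s$. Put $v=C_0+1$, and fix $R$ with $4R^2>v$. For large $s$, we have $V\ge v$ on $|x|\ge R$. Let $B_i=[-R,R]\times[i,i+1]$ and $o=(0,0)$.

Take a $V$-geodesic from $(0,-T')$ to $(0,T'')$. Let $u$ be its last point in the strip $|x|\le R$ with time at most $-1$. Let $u'$ be its first point in the strip with time at least $1$. Rerouting the path through $o$ gives
$$D\le W_s^V(u;u')-W_s^V(u;o)-W_s^V(o;u').\tag{5.5}$$

There are integers $i\le-2$ and $j\ge1$ with $u\in B_i$ and $u'\in B_j$. Write $\ell=j-i$. Below, $Z_{ij}$ denotes a nonnegative variable, defined for each deterministic pair $(i,j)$, with $\|Z_{ij}\|_p\le C_p\sqrt\ell$ for every $p$. It may change from line to line.

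*The rerouted path.* Go from $u$ to $(0,i+2)$, then through the integer points of the time axis to $(0,j-1)$, and then to $u'$. This route contains $o$. Lemma 4.1 bounds its first and last pieces, uniformly over $u\in B_i$ and $u'\in B_j$. The other $\ell-3$ pieces are independent copies of $Y_s(1)$. By Rosenthal's inequality,
$$W_s^V(u;o)+W_s^V(o;u')\ge-C_0\ell-Z_{ij}.\tag{5.6}$$

*The original path.* Let $\kappa\in\{0,v\}$ and let $k\le l$ be integers. For $z\in B_k$ and $z'\in B_l$,
$$W_s^\kappa(z;z')\le W_s^\kappa(0,k-1;0,l+2)-W_s^\kappa(0,k-1;z)-W_s^\kappa(z';0,l+2).$$
By (2.2), (2.3) and (P), it follows that
$$\Big\|\Big(\sup_{B_k\times B_l}W_s^\kappa+\kappa(l-k)\Big)_+\Big\|_p\le C_p(l-k+1)^{1/3}.\tag{5.7}$$

If the geodesic avoids the strip during the times $[-1,1]$, it stays in $|x|\ge R$ between $u$ and $u'$. Then $W_s^V(u;u')\le W_s^v(u;u')$.

Otherwise let $z,z'\in B_{-1}\cup B_0$ be its first and last points in the strip during $[-1,1]$. Then
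$$W_s^V(u;u')\le W_s^v(u;z)+W_s^0(z;z')+W_s^v(z';u').$$
In both cases, (5.7) gives
$$W_s^V(u;u')\le-v\ell+Z_{ij}.\tag{5.8}$$

Combining (5.5), (5.6) and (5.8), we get $D\le\sup_{i\le-2,\,j\ge1}(Z_{ij}-(j-i))$. There are at most $\ell$ pairs with $j-i=\ell$. Therefore
$$\mathbb ED^4\le\sum_{i,j}\frac{\mathbb EZ_{ij}^{16}}{(j-i)^{12}}\le C\sum_{\ell\ge3}\ell\cdot\ell^{-4}<\infty.\qquad∎$$

### 5.3 The Gaussian limit

**Proposition 5.3.** There are constants $\sigma_*,\gamma_*>0$ such that, whenever $s\to\infty$ and $T\to\infty$, at any relative rate,
$$\frac{\mathbb EY_s(T)}T\to-\gamma_*,\qquad\frac{\operatorname{Var}Y_s(T)}T\to\sigma_*^2,\qquad\frac{Y_s(T)-\mathbb EY_s(T)}{\sqrt T}\overset d\to\mathcal N(0,\sigma_*^2).$$
Moreover, $\|Y_s(T)-\mathbb EY_s(T)\|_4\le C\sqrt T$ for large $s$ and all $T\ge1$.

*Proof.* Set $X([t,t'])=W_s^V(0,t;0,t')$. By Proposition 5.2, every division of $[0,T]$ into blocks of length at least $1$ gives a $(K,4)$-additive system. Using blocks with lengths in $[1,2]$, the fourth moment bound follows from Lemma 5.1(a), (5.1) and (5.4).

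Now use blocks of integer length $m$, except for a last block with length in $[m,2m)$. Lemma 5.1(b) and (5.3) give the variance asymptotics and the Gaussian limit, with
$$\sigma_*^2=\lim_{m\to\infty}\operatorname{Var}Y(m)/m.$$
Lemma 5.1(a) also gives $\limsup|\mathbb EY_s(T)/T-\mathbb EY(m)/m|\le K/m$ for every $m$. So $\mathbb EY_s(T)/T$ tends to a limit $-\gamma_*$, and $|\mathbb EY(m)+\gamma_*m|\le K$ for every $m$. Since $\mathbb EY(m)\le m^{1/3}\mathbb E\chi_0\to-\infty$, we have $\gamma_*>0$.

It remains to prove $\sigma_*>0$. Take $T$ to be an integer. Let $\mathcal F_i$ be generated by the marked points with times in $(i,i+1]$, and put $X_i=X([i,i+1])$. For $1\le i\le T-2$,
$$Y_s(T)=X([0,i])+X_i+X([i+1,T])+D_i,\qquad D_i\ge0,\quad\mathbb ED_i\le2K .$$
The first and third terms are independent of $\mathcal F_i$. Therefore
$$\mathbb E[Y_s(T)\mid\mathcal F_i]-\mathbb EY_s(T)\ge X_i-\mathbb EX_i-2K .$$
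The $\sigma$-fields $\mathcal F_i$ are independent, so Bessel's inequality gives
$$\operatorname{Var}Y_s(T)\ge\sum_i\operatorname{Var}\mathbb E[Y_s(T)\mid\mathcal F_i]\ge(T-2)\,\mathbb E\big(Y_s(1)-\mathbb EY_s(1)-2K\big)_+^2 .$$
Hence $\sigma_*^2\ge\mathbb E(\chi_1-\mathbb E\chi_1-2K)_+^2$. This is positive because $\chi_1$ is unbounded above, by (4.5). ∎

**Proof of Theorem 3(b).** The limit as $T\to0$ follows from (4.4). Given $T_j\to\infty$, use (5.3) to choose $s_j\to\infty$ so that $Y_{s_j}(T_j)$ and $Y(T_j)$ differ by at most $1/j$ in mean, in variance and in Lévy distance. Then apply Proposition 5.3. ∎

## 6. Proof of Theorem 2

Put $\sigma^2=\sigma_*^2/2$ and $\gamma=\gamma_*/2$. Here $\theta\sim1-q$ and $\beta\to\infty$. Since
$$T_n=\beta/2+\log2+O(e^{-\beta}),$$
we have
$$2M_n=g(n)+O(Ne^{-n\theta}),\qquad\text{where } g(k):=k\sqrt\theta+2N\log2 .\tag{6.1}$$
By passing to subsequences, it suffices to treat the cases $\beta\le n^{0.02}$ and $\beta>n^{0.02}$ separately.

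### 6.1 The case $\beta\le n^{0.02}$

Here $N^{1/3}\ge n^{0.16}$, so the error in Proposition 3.1 is $o(N^{1/3})$. Also
$$T_nN^{1/3}\sim\tfrac12n\theta^{5/6},\qquad T_nN^{2/3}\sim\tfrac12n\theta^{2/3}.$$
Theorem 2 therefore follows from (5.2) and Proposition 5.3. Together with (5.4), these also give, in this case,
$$\|L_n-2M_n\|_p\le C_p\,\beta\,\theta^{-1/6},\qquad\|L_n-\mathbb EL_n\|_4\le C\sqrt{n\theta^{2/3}}.\tag{6.2}$$

### 6.2 Cutting the permutation

To reach arbitrarily large $\beta$, we prove approximate additivity for the permutation itself. For an interval $U$ of positions, let $L(U)$ be the length of the longest increasing subsequence of $w$ on $U$. For adjacent intervals $I,J$, put
$$D=L(I)+L(J)-L(I\cup J)\ge0 .$$

**Lemma 6.1.**

(a) For all $q<1$, $\|D\|_4\le C(1+1/\theta)$.

(b) Let $h=\lceil\theta^{-1}\log^2\theta\rceil$. If $\theta$ is small and $|I|,|J|\ge3h$, then
$$\|D-2N\log2\|_2\le C\theta^{-1/6-0.001}.$$

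*Proof.* By (M1) we may assume $I=[1,a]$ and $J=[a+1,n]$.

(a) Delete the entries of $I$ with value greater than $a$, and the equally many entries of $J$ with value at most $a$. Increasing subsequences in what remains of $I$ and $J$ can be concatenated. So $D\le2\#\{i\le a:w(i)>a\}$. By (M2),
$$\|D\|_4\le2\sum_{t\ge1}(2q^t)^{1/4}\le C(1+1/\theta).$$

(b) Let $I_1=(a-3h,a]$, $J_1=(a,a+3h]$ and $B=I_1\cup J_1$. Put $I_0=I\setminus I_1$ and $J_0=J\setminus J_1$. Define
$$\mathcal A=\{|w(i)-i|\le h+\operatorname{dist}(i,B)\text{ for all }i\}.$$
By (M2), $\mathbb P(\mathcal A^c)\le2q^h(6h+2/(1-q))$, which is smaller than any power of $\theta$. By (a) and Hölder's inequality, the contribution of $\mathcal A^c$ is negligible.

On $\mathcal A$, the values on $I_0$ are at most $a-2h+1$, those on $J$ are at least $a-h+1$, and those on $B$ are at least $a-4h+1$. Thus every value on $I_0$ lies below every value on $J$. Let $r_0$ be the number of values on $B$ that lie below some value on $I_0$. Then $r_0\le2h$, and all these values occur on $I_1$.

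Symmetrically, every value on $J_0$ lies above every value on $I$. The number $r_0'$ of values on $B$ lying above some value on $J_0$ is at most $2h$, and all these values occur on $J_1$.

Let $F(r)$ be the greatest length of an increasing subsequence on $I_0$, possibly empty, whose values exceed at most $r$ of the values on $B$. Define $F'(r')$ symmetrically for $J_0$. Let $L(U;r,r')$ be the length of the longest increasing subsequence on $U$ after its $r$ smallest and $r'$ largest values are deleted. On $\mathcal A$, with maxima over $0\le r\le r_0$ and $0\le r'\le r_0'$,
$$\begin{aligned}
L(I\cup J)&=\max_{r,r'}\{F(r)+L(B;r,r')+F'(r')\},\\
L(I)&=\max_r\{F(r)+L(I_1;r,0)\},\\
L(J)&=\max_{r'}\{L(J_1;0,r')+F'(r')\}.
\end{aligned}\tag{6.3}$$

Let $E$ be the maximum of $|L(U;r,r')-g(|U|-r-r')|$ over the triples $(B;r,r')$, $(I_1;r,0)$ and $(J_1;0,r')$ with $0\le r,r'\le2h$. For each such deterministic triple, (M1) shows that $L(U;r,r')$ has the law of $L_k$ with the same $q$, where $k=|U|-r-r'\in[h,6h]$.

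For small $\theta$, these sizes satisfy $k\theta\le k^{0.02}$. So (6.1) and (6.2) give
$$\|E\|_2\le C_p\,h^{2/p}\,\theta^{-1/6}\log^2\theta\le C\theta^{-1/6-0.001},$$
on choosing $p$ large.

Put $F_*=\max_{r\le r_0}(F(r)-r\sqrt\theta)$, and define $F_*'$ likewise. Since $g$ is affine, the three quantities in (6.3) are within $E$ of
$$F_*+g(6h)+F_*',\qquad F_*+g(3h),\qquad g(3h)+F_*',$$
respectively. As $2g(3h)-g(6h)=2N\log2$, we get $|D-2N\log2|\le3E$ on $\mathcal A$. ∎

### 6.3 The case $\beta>n^{0.02}$

Let $m=\lceil\theta^{-1.01}\rceil$. Since $n>\theta^{-1/0.98}$, we have $n/m\to\infty$. Divide $[1,n]$ into $k$ intervals $U_i$ with sizes $m_i\in[m,2m)$.

These sizes satisfy $m_i\theta\to\infty$ and $m_i\theta\le m_i^{0.02}$. The conclusions of Section 6.1 hold along every sequence of such sizes, and therefore uniformly in $i$. Thus the independent variables $L(U_i)$ satisfy
$$\sum_i\operatorname{Var}L(U_i)\sim\sigma^2n\theta^{2/3}.$$
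By (6.2), their fourth-moment Lyapunov ratio is $O(m/n)$. Their sum is therefore asymptotically Gaussian.

By (M1) and Lemma 6.1(b), the variables $X(U)=L(U)-2N\log2$ form a $(K,2)$-additive system with $K=C\theta^{-1/6-0.001}$. Since $k\le n\theta^{1.01}$, Lemma 5.1(a) gives
$$L_n=\sum_iL(U_i)-2(k-1)N\log2+\mathcal R,$$
where
$$\operatorname{Var}\mathcal R\le Cn\theta^{2/3+0.008},\qquad|\mathbb E\mathcal R|\le Cn\theta^{5/6+0.009}.$$
The first bound yields the variance asymptotics and the central limit theorem.

For the mean, (6.1) gives
$$\sum_i2M_{m_i}-2(k-1)N\log2=2M_n+O(k).$$
Also $\mathbb EL(U_i)=2M_{m_i}-(\gamma+o(1))m_i\theta^{5/6}$ uniformly in $i$, and $k=o(n\theta^{5/6})$. Summing completes the proof of Theorem 2. ∎

## 7. Proof of Corollary 4

We first treat $q$ bounded away from $1$. By Lemma 6.1(a), the variables $L(U)$ are then $(K,2)$-additive with a fixed $K$, for any division into blocks.

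*The case $q\to q_0\in(0,1)$.* Apply Lemma 5.1(b) with $\tau_n=n$ and blocks of size $m$, the last being shorter than $2m$. It gives $\operatorname{Var}L_n/n\to c^2$ and $(L_n-\mathbb EL_n)/\sqrt n\to\mathcal N(0,c^2)$, where $c$ depends only on $q_0$.

For the constant sequence $q=q_0$, [BB, Theorem 1] states that $(L_n-an)/\sqrt n$ has a nondegenerate Gaussian limit for some constant $a$. Hence $c>0$.

*The case $nq\to\lambda<\infty$.* The variables $c_i=\#\{j>i:w(j)<w(i)\}$ are independent, with $\mathbb P(c_i=l)\propto q^l$ for $0\le l\le n-i$. Their sum $\operatorname{inv}(w)$ converges to $\operatorname{Poisson}(\lambda)$ and has bounded moments.

With probability $1-O(nq^2)$, every $c_i$ is $0$ or $1$ and no two consecutive ones equal $1$. In that event $w$ is a product of disjoint adjacent transpositions, and $n-L_n=\operatorname{inv}(w)$. We always have $0\le n-L_n\le\operatorname{inv}(w)$. So $n-L_n\to\operatorname{Poisson}(\lambda)$ with all moments.

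*The case $q\to0$ and $nq\to\infty$.* Apply Lemma 5.1(b) with $\tau_n=nq$ and blocks of size $\lfloor m/q\rfloor$, the last being less than twice as long. The previous case gives $\sigma_m^2=m$. Thus $L_n$ is asymptotically Gaussian, with variance asymptotic to $nq$.

Every subsequence of $(q_n)$ has a further subsequence covered by one of these three cases, by Theorem 1, or by Theorem 2. Parts (a) and (b) now follow from Theorem 3(a) and the convergence of types theorem. In the degenerate case $nq\to0$ we have $\mathbb P(L_n=n)\to1$, so no continuous limit law is possible.

For (c), consider the ratio of $\operatorname{Var}L_n$ to $q(n^{1/3}+n(1-q)^{2/3})$. In each of the five regimes, subject to $q\ge1/n$, it has a finite positive limit. For fixed $n\ge2$ it is positive and continuous in $q\in[1/n,1]$. Hence no sequence of pairs $(n,q)$ in the stated range can make it tend to $0$ or $\infty$. ∎
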